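\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\ALG}{\mathscr{M}}
\newcommand{\vn}{\mathscr{R}}
\newcommand{\iso}{\mathcal{T}}
\newcommand{\Ber}{\mathbb{B}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\Ker}{\textnormal{Ker}}

\title{Gaussian Factors of Bernoulli Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Gaussian action of an orthogonal representation of a countably infinite group is shown to be isomorphic to a Bernoulli shift exactly when the representation is faithful and dual integrable, that is, contained in a multiple of the regular representation. Every faithful Gaussian factor of a Bernoulli shift is therefore Bernoulli. For amenable groups this is a consequence of Ornstein theory, whose factor theorem fails in the nonamenable case. The same characterization is obtained for the full automorphism group of any unimodular transitive graph. The proof treats invariant spaces as Hilbert modules over a von Neumann algebra with random coefficients, and makes no use of entropy.
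\end{abstract}

{
\hypersetup{linkcolor=black}
\tableofcontents
}

\section{Introduction}

This paper determines which Gaussian actions of a countable group are isomorphic to Bernoulli shifts. An orthogonal representation of a group $\Gamma$ defines a probability preserving action on the sample space of a Gaussian process (see e.g. \cite[App. E]{Kechris10}), and all centered stationary Gaussian processes arise in this way. The regular representation produces independent variables, so a subrepresentation of one of its multiples produces a factor of a Bernoulli shift. For $\Gamma=\Z$ these are the processes with absolutely continuous spectrum, and Ornstein theory shows that they are isomorphic to independent processes \cite{Ornstein74}. The same holds for essentially free actions of amenable groups \cite{OW87}. In both cases the reason is the general theorem that factors of Bernoulli shifts are Bernoulli.

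That theorem does not extend to all groups. By work of Popa and Sasyk \cite{Popa06,PS07}, every infinite group with property (T) has Bernoulli shifts with factors that are not Bernoulli. To decide which natural factors are Bernoulli is a basic open problem of the nonamenable theory, for which we refer to the survey \cite{Bowen20}. For Gaussian factors the following is available. Multiples of the regular representation give Bernoulli shifts by definition, and representations induced from an amenable subgroup can be reduced to \cite{OW87} by the coinduction method of Stepin \cite{Stepin75}. For sofic groups, Hayes \cite{Hayes17} proved that nontrivial Gaussian factors of Bernoulli shifts have infinite entropy. By Seward's factor theorem \cite{Seward20}, the free ones are then \emph{weakly} isomorphic to a Bernoulli shift, meaning that each of the two systems is a factor of the other. On transitive graphs, Backhausz and Vir\'ag \cite{BV17} characterized the spectral measures of factors of independent processes. We know of no earlier solution of the isomorphism problem for general groups.

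We solve it for all countably infinite groups, and for all unimodular transitive graphs. The starting point is the idea of Barbieri, Hern\'andez and Paternostro \cite{BHP15}, introduced there for the study of frames. An invariant subspace of a dual integrable representation is a Hilbert module, whose inner product is a bracket with values in the group von Neumann algebra, and basis properties of orbits are properties of this bracket. An orthonormal basis made of orbits would be an independent generator for the Gaussian action. Such a basis usually does not exist, for instance when the dimension of the module is finite and not an integer. We will show that it always exists if the generators may depend on an auxiliary free action, and then that the Gaussian action can supply this auxiliary action by itself.

\subsection{Setting}

Let $V$ be a countably infinite set with a base point $o$. Let $G$ be a closed group of permutations of $V$, with the topology of pointwise convergence. We assume throughout that $G$ is transitive, that the stabilizer $K$ of $o$ is compact, and that $G$ is unimodular. There are two main examples:
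\begin{itemize}
\item a countably infinite group $G=\Gamma$, acting on $V=\Gamma$ by left translations, in which case $K$ is trivial;
\item the automorphism group of an infinite, connected, locally finite, transitive and unimodular graph with vertex set $V$.
\end{itemize}
Unimodularity will only be used through the mass transport principle \cite{BLPS99}: if $f:V\times V\to[0,\infty]$ is invariant under the diagonal action, then
\begin{equation}\label{eq:MTP}
\sum_{v\in V}f(o,v)=\sum_{v\in V}f(v,o).
\end{equation}

A \emph{$G$-system} is a Borel action of $G$ on a standard probability space that preserves the measure. It is \emph{essentially free} if almost every point has trivial stabilizer. A measurable map is \emph{equivariant} if, for each $g\in G$, it commutes with $g$ almost everywhere. A \emph{factor map} is an equivariant measure preserving map, and an \emph{isomorphism} is a factor map that is invertible modulo null sets. An isomorphism between two extensions of a system $Z$ is \emph{over $Z$} if it leaves the $Z$ coordinate unchanged. The \emph{Bernoulli shift} with base a standard probability space $\Lambda$ is the product $\Lambda^V$, on which $G$ permutes the coordinates. We write
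$$
\Ber=[0,1]^V .
$$
All atomless standard probability spaces are isomorphic, so $\Ber\times\Ber\cong\Ber$.

Hilbert spaces are separable and, unless otherwise stated, real. By a \emph{representation} we mean a strongly continuous orthogonal representation $\Pi$ of $G$ on such a space $\Hil$. The permutation representation on $\ell_2(V)$ is denoted by $\lambda$, and the canonical basis by $\{\delta_v\}_{v\in V}$.

Averaging over small compact open subgroups shows that vectors with open stabilizer are dense in $\Hil$, and each of them has a countable orbit. Fix a countable, dense and invariant set $D$ of such vectors. The \emph{Gaussian action} of $\Pi$ is
$$
X_\Pi=(\R^D,\mu),\qquad (gx)_{\Pi(g)h}=x_h ,
$$
where $\mu$ is the centered Gaussian measure with covariance $\int x_hx_{h'}\,d\mu=\langle h,h'\rangle$. Choose Borel maps $q_j:\Hil\to D$ with $\|q_j(h)-h\|\leq 2^{-j}$, and set
$$
W(h,x)=\lim_{j\to\infty}x_{q_j(h)}
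$$
if the limit exists, and $W(h,x)=0$ otherwise. This function is jointly Borel, and for each $h$ the limit exists almost surely. The map $h\mapsto W(h,\cdot)$ is a linear isometry onto a Gaussian subspace of $L^2(\mu)$. For fixed $g$ and $h$ one has $W(\Pi(g)h,gx)=W(h,x)$ almost surely, and $W(h,x)=x_h$ almost surely if $h\in D$. Any countable invariant set of vectors with dense linear span may replace $D$ without changing the isomorphism class. In particular $X_\lambda\cong\Ber$ and $X_{\Pi_1\oplus\Pi_2}\cong X_{\Pi_1}\times X_{\Pi_2}$.

\begin{defi}\label{def:dual}
A representation $\Pi$ is \emph{dual integrable} if it admits a \emph{Helson map}, that is, a linear isometry $\iso:\Hil\to L^2(G,\ell_2(\N))$ such that
$$
\iso[\Pi(g)h]=\iso[h](g^{-1}\,\cdot)\quad\forall\,g\in G,\ \forall\,h\in\Hil .
$$
\end{defi}

These names come from the discrete case. Let $\vn(\Gamma)$ be the von Neumann algebra of the right regular representation $\rho$ of $\Gamma$, and let $\tau_\Gamma$ be its canonical trace. In \cite{BHP14,BHP15} a unitary representation is called dual integrable if it has a sesquilinear \emph{bracket} with values in $L^1(\vn(\Gamma))$ satisfying
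\begin{equation}\label{eq:classical}
\langle\varphi,\Pi(\gamma)\psi\rangle=\tau_\Gamma([\varphi,\psi]\rho(\gamma)).
\end{equation}
By \cite[Th. 4]{BHP15} and the Plancherel theorem, this is equivalent to being contained in a multiple of the regular representation. So for $G=\Gamma$, Definition \ref{def:dual} says that the complexification of $\Pi$ is dual integrable in that sense.

\subsection{Results}

The main result is the following.

\begin{theo}\label{theo:main}
For a representation $\Pi$ of $G$ the following are equivalent
\begin{itemize}
\item[i.] $X_\Pi$ is isomorphic to $\Ber$
\item[ii.] $X_\Pi$ is isomorphic to a Bernoulli shift whose base is not a single atom
\item[iii.] $\Pi$ is faithful and $X_\Pi$ is a factor of a Bernoulli shift
\item[iv.] $\Pi$ is faithful and dual integrable.
\end{itemize}
\end{theo}

Its proof has three steps. In Section \ref{sec:modules} we let the bracket take values in an algebra of random operators. In that algebra every projection is equivalent to a diagonal one, and this yields equivariant orthonormal bases.

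\begin{theo}\label{theo:basis}
Let $Z$ be an essentially free ergodic $G$-system and let $\Pi$ be dual integrable. Then there are sets $A_n(z)\subset V$ and vectors $\xi_{n,v}(z)\in\Hil$, for $n\in\N$ and $v\in V$, depending measurably on $z\in Z$, such that for each $g\in G$ and a.e. $z$
$$
A_n(gz)=gA_n(z),\qquad \xi_{n,gv}(gz)=\Pi(g)\xi_{n,v}(z),
$$
and $\{\xi_{n,v}(z):n\in\N,\ v\in A_n(z)\}$ is an orthonormal basis of $\Hil$ for a.e. $z$.
\end{theo}

The coordinates of a Gaussian vector in such a basis are independent. In Section \ref{sec:relative} we redistribute their digits over $V$, which removes all dependence on the dimension of the module.

\begin{theo}\label{theo:relative}
Let $Z$ be an essentially free ergodic $G$-system and let $\Pi$ be nonzero and dual integrable. Then $Z\times X_\Pi$ and $Z\times\Ber$ are isomorphic over $Z$.
\end{theo}

In Section \ref{sec:absorption} we dispose of the auxiliary system. We show that a second copy of $X_\Pi$ can be recorded, with small error, in an arbitrarily small perturbation of the first copy. A category argument then gives an exact statement.

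\begin{theo}\label{theo:absorption}
If $\Pi$ is faithful and dual integrable, then $X_\Pi\times X_\Pi\cong X_\Pi$.
\end{theo}

Theorem \ref{theo:main} is deduced in Section \ref{sec:characterization}, together with the next three corollaries. The first one is the form taken on a general group by the classical criterion of absolutely continuous spectrum.

\begin{cor}\label{cor:process}
Let $\Gamma$ be a countably infinite group with no nontrivial finite normal subgroup. A nonzero centered stationary Gaussian process $\{x_\gamma\}_{\gamma\in\Gamma}$ is isomorphic to an i.i.d. process if and only if there is a positive $F\in L^1(\vn(\Gamma))$ with
$$
\mathbb{E}[x_e\,x_\gamma]=\tau_\Gamma(F\rho(\gamma))\quad\forall\,\gamma\in\Gamma .
$$
\end{cor}

\begin{cor}\label{cor:graphs}
Suppose that $G$ has no nontrivial compact normal subgroup, as is the case for the automorphism group of a regular tree of degree at least $3$. Then every nonzero centered Gaussian process on $V$ that is a $G$-equivariant factor of an i.i.d. process on $V$ is $G$-equivariantly isomorphic to $\Ber$.
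\end{cor}

For the last one, write an arbitrary representation of $\Gamma$ as $\Pi=\Pi_r\oplus\Pi_s$, where $\Pi_r$ is the sum of a maximal orthogonal family of dual integrable subrepresentations. Then $\Pi_s$ has no nonzero dual integrable subrepresentation. For sofic groups $X_{\Pi_s}$ does not have positive entropy \cite{Hayes17}, so the following is a splitting of Pinsker type.

\begin{cor}\label{cor:splitting}
Let $\Gamma$ be countably infinite and $\Pi_r\neq0$. Then $\Gamma_0=\Ker\,\Pi_r$ is finite and
$$
X_\Pi\cong X_{\Pi_s}\times[0,1]^{\Gamma/\Gamma_0}.
$$
\end{cor}

Besides \cite{BHP15}, the proofs draw on several known ideas. The comparison of projections is due to Murray and von Neumann \cite{MvN36}. The use of an auxiliary free action in place of a missing subgroup comes from the work of Bowen \cite{Bowen12} and Seward \cite{Seward22} on isomorphisms between Bernoulli shifts, and Lemma \ref{lem:marks} is close to the compression of Bernoulli extensions in \cite{BHI18}. Obtaining an isomorphism by Baire category goes back to Burton and Rothstein \cite{BR77}. Encoding modulo a fine grid, after subtracting an interference known to the encoder, is a device from information theory \cite{Costa83,CW01}. We do not treat connected or nonunimodular groups, and we do not claim that the isomorphisms are finitary.

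\section{Modules with random coefficients}\label{sec:modules}

In this section and in the next one, $(Z,\nu)$ is an essentially free ergodic $G$-system. We will first build the algebra in which brackets take their values, and then use it to prove Theorem \ref{theo:basis}.

\subsection{The algebra of equivariant fields}

Freeness is needed in the following form.

\begin{lem}\label{lem:labels}
There are measurable maps $s_v:Z\to G$ and $\kappa_v:Z\to[0,1)$, for $v\in V$, such that on an invariant conull set
$$
s_v(z)o=v,\qquad s_{gv}(gz)=g\,s_v(z),\qquad \kappa_{gv}(gz)=\kappa_v(z),
$$
and the \emph{labels} $\kappa_v(z)$, $v\in V$, are pairwise distinct. The law of $\kappa_o$ has no atoms.
\end{lem}
\begin{proof}
By Varadarajan's theorem (see \cite[\S 2.1]{Zimmer84}) we may regard $Z$ as an invariant Borel subset of a compact metric space with a continuous action. There the points with nontrivial stabilizer form a $\sigma$-compact invariant set, which we discard. The $K$-orbits are compact, so there is a Borel set $Y\subset Z$ meeting each of them exactly once.

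The elements $g$ with $go=v$ form a coset $g_0K$, so exactly one of them satisfies $g^{-1}z\in Y$. Call it $s_v(z)$. Take a Borel injection $\iota:Y\to[0,1)$ and set $\kappa_v(z)=\iota(s_v(z)^{-1}z)$. The identities follow from the uniqueness of $s_v(z)$, and the labels are distinct by freeness. For fixed $t$, the infinitely many events $\{\kappa_v=t\}$ are disjoint and have the same probability, so they are null.
\end{proof}

Let $\ALG$ be the real $*$-algebra of essentially bounded measurable fields $z\mapsto T(z)$ of operators on $\ell_2(V)$ that satisfy
$$
T(gz)=\lambda(g)T(z)\lambda(g)^{-1}
$$
for each $g$ and a.e. $z$. Fields that agree almost everywhere are identified. For $G=\Gamma$ this is a real form of the crossed product of $L^\infty(Z)$ by $\Gamma$, and its constant fields are the real elements of $\vn(\Gamma)$. The algebra $\ALG$ is closed under almost everywhere strong limits of bounded sequences. Hence, together with $T$, it contains the partial isometry of the polar decomposition of $T$, which is the strong limit of $T(T^*T+1/j)^{-1/2}$. We set
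$$
\tau(T)=\int_Z\langle T(z)\delta_o,\delta_o\rangle\,d\nu(z).
$$
Applying (\ref{eq:MTP}) to $f(v,w)=\int\langle T(z)\delta_v,\delta_w\rangle^2d\nu(z)$ gives
\begin{equation}\label{eq:trace}
\tau(T^*T)=\tau(TT^*).
\end{equation}
If this number is zero, then $T(z)\delta_o=0$ almost everywhere, so $T=0$ by equivariance.

Two kinds of elements of $\ALG$ will be used. For an interval $J$, let $d_J(z)$ be the diagonal projection onto $\ell_2(\{v:\kappa_v(z)\in J\})$. For a $G$-orbit $O\subset V\times V$, let $a_O$ be the constant field whose matrix is the indicator of $O$. Stabilizers are compact and $G$ is transitive, so the row and column sums of this matrix are uniformly bounded, and $a_O$ is a bounded operator.

\begin{lem}\label{lem:factor}
If $p,q\in\ALG$ are nonzero projections, then $qTp\neq0$ for some $T\in\ALG$.
\end{lem}
\begin{proof}
By ergodicity, $p(z)$ and $q(z)$ are both nonzero for a.e. $z$. If the claim fails, we can find such a $z$, with distinct labels, for which
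$$
q(z)\,d_J(z)\,a_O\,d_{J'}(z)\,p(z)=0
$$
for all orbits $O$ and all intervals $J,J'$ with rational endpoints. Given $v,w\in V$, let $O$ be the orbit of $(w,v)$, and let $J$ and $J'$ decrease to the points $\kappa_w(z)$ and $\kappa_v(z)$. Then $d_J(z)a_Od_{J'}(z)$ converges strongly to $\langle\cdot,\delta_v\rangle\delta_w$. It follows that $p(z)\delta_v=0$ or $q(z)\delta_w=0$. This holds for all $v$ and $w$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:diagonal}
For every projection $p\in\ALG$ there are $t\in[0,1]$ and $w\in\ALG$ such that $w^*w=d_{[0,t)}$ and $ww^*=p$.
\end{prop}
\begin{proof}
The function $t\mapsto\tau(d_{[0,t)})=\nu(\kappa_o<t)$ is continuous and goes from $0$ to $1$. Choose $t$ so that $d=d_{[0,t)}$ has the same trace as $p$. Consider a maximal family of nonzero partial isometries in $\ALG$ whose initial projections are mutually orthogonal and lie under $d$, and whose final projections are mutually orthogonal and lie under $p$. The family is countable, since the initial projections have positive traces with finite sum. Its sum $w$ is thus a partial isometry in $\ALG$.

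By (\ref{eq:trace}), the projections $d'=d-w^*w$ and $p'=p-ww^*$ have equal traces. If they were nonzero, Lemma \ref{lem:factor} would provide $T$ with $p'Td'\neq0$, and the polar part of $p'Td'$ could be added to the family. So $d'=p'=0$.
\end{proof}

\subsection{Brackets and orthonormal bases}

A \emph{Bessel field} for $\Pi$ is a measurable family $\xi=\{\xi_v(z)\}_{v\in V}\subset\Hil$, satisfying $\xi_{gv}(gz)=\Pi(g)\xi_v(z)$, whose synthesis operators
$$
T_\xi(z):\ell_2(V)\to\Hil,\qquad \delta_v\mapsto\xi_v(z),
$$
are essentially bounded. Bessel fields form a right $\ALG$-module under the rule $T_{\xi F}=T_\xi F$. In \cite[Th. 2]{BHP15} the bracket (\ref{eq:classical}) of a vector is identified with the Gram operator of its orbit. Here we take this as the definition, and set
$$
[\xi,\eta]=T_\eta^*T_\xi\in\ALG .
$$
Then $[\xi F,\eta F']=F'^*[\xi,\eta]F$. The nonzero vectors $\xi_v(z)$ are orthonormal for a.e. $z$ exactly when $[\xi,\xi]$ is a diagonal projection.

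\begin{lem}\label{lem:generators}
If $\Pi$ is dual integrable, there are Bessel fields $\psi_n$, $n\in\N$, such that the ranges of the operators $T_{\psi_n}(z)$ span a dense subspace of $\Hil$ for a.e. $z$.
\end{lem}
\begin{proof}
Let $\iso$ be a Helson map, and let $\{e_n\}$ be an orthonormal basis of $L^2(K,\ell_2(\N))$, where $K$ carries the restriction of the Haar measure of $G$. Define
$$
(C_n(z)h)(v)=\int_K\big\langle\iso[h](s_v(z)k),e_n(k)\big\rangle\,dk .
$$
The cosets $s_v(z)K$ partition $G$, so $\sum_n\|C_n(z)h\|^2_{\ell_2(V)}=\|h\|^2$. Lemma \ref{lem:labels} gives $C_n(gz)\Pi(g)=\lambda(g)C_n(z)$. Thus $C_n^*$ is the synthesis operator of a Bessel field $\psi_n$. The kernels of the $C_n(z)$ have trivial intersection, which is the stated density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:basis}]
We first orthogonalize the generators of Lemma \ref{lem:generators}, in the manner of \cite[\S 3]{BHP15}. Suppose that $\eta_1,\dots,\eta_{n-1}$ are Bessel fields whose synthesis operators are partial isometries with mutually orthogonal ranges. Set
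$$
\varphi_n=\psi_n-\sum_{j<n}\eta_j[\psi_n,\eta_j],
$$
so that $T_{\varphi_n}(z)$ is $T_{\psi_n}(z)$ followed by the projection onto the orthogonal complement of those ranges. Let $T_{\eta_n}(z)$ be the polar part of $T_{\varphi_n}(z)$. It is the strong limit of $T_{\varphi_n}([\varphi_n,\varphi_n]+1/j)^{-1/2}$, so it is measurable and equivariant.

By induction, $p_n=[\eta_n,\eta_n]$ is a projection and $[\eta_n,\eta_m]=0$ for $n\neq m$. The range of $T_{\psi_n}(z)$ lies in the sum of the ranges of $T_{\eta_1}(z),\dots,T_{\eta_n}(z)$. Hence $\Hil$ is the orthogonal sum of the ranges of all the $T_{\eta_n}(z)$.

Now use Proposition \ref{prop:diagonal} to write $p_n=w_nw_n^*$ with $w_n^*w_n=d_{[0,t_n)}$, and set $\xi_n=\eta_nw_n$. Then $T_{\xi_n}(z)$ has the same range as $T_{\eta_n}(z)$, and
$$
[\xi_n,\xi_n]=w_n^*p_nw_n=d_{[0,t_n)} .
$$
The theorem follows with $A_n(z)=\{v:\kappa_v(z)<t_n\}$.
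\end{proof}

\section{Relative isomorphisms}\label{sec:relative}

This section turns the bases of Theorem \ref{theo:basis} into independent coordinates for the Gaussian action.

\subsection{Independent marks}

An \emph{index field} is a measurable family of sets $I(z)\subset\N\times V$, nonempty for a.e. $z$, with $I(gz)=gI(z)$. Here $G$ acts on the second coordinate only, and a subset $A$ of $V$ is identified with $\{1\}\times A$. For a standard probability space $\Lambda$, we denote by $Z\ltimes\Lambda^I$ the $G$-system of pairs
$$
\big(z,\{u_i\}_{i\in I(z)}\big),
$$
where $z$ has law $\nu$ and, given $z$, the \emph{marks} $u_i$ are independent with the law of $\Lambda$. It is realized in $Z\times(\Lambda\cup\{*\})^{\N\times V}$ by writing $*$ at the indices outside $I(z)$.

\begin{lem}\label{lem:marks}
For any index fields $I$ and $I'$, the systems $Z\ltimes[0,1]^I$ and $Z\ltimes[0,1]^{I'}$ are isomorphic over $Z$.
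\end{lem}
\begin{proof}
An isomorphism of $[0,1]$ with $[0,1]^\N$, applied to each mark, replaces $I(z)$ by $I(z)\times\N$. So it suffices to find bijections $I(z)\times\N\to I'(z)\times\N$ that depend measurably and equivariantly on $z$. The Schr\"oder--Bernstein bijection is defined canonically from a pair of injections by following chains of preimages, so it inherits both properties from them. By symmetry, we only have to construct injections in one direction.

By ergodicity there is an $n$ such that $A(z)=\{v:(n,v)\in I'(z)\}$ is nonempty for a.e. $z$. Enumerate the orbits $O_1,O_2,\dots$ of $G$ on $V\times V$, and recall that their rows and columns are finite. Given $v\in V$, define in turn
\begin{itemize}
\item $k$, the least index such that $(v,a)\in O_k$ for some $a\in A(z)$;
\item $a$, the element with smallest label among those $a\in A(z)$ with $(v,a)\in O_k$;
\item $r$, the rank of $\kappa_v(z)$ among the labels of the finite set $\{v':(v',a)\in O_k\}$.
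\end{itemize}
The map $v\mapsto(a,k,r)$ is a measurable equivariant injection of $V$ into $A(z)\times\N^2$. With a fixed bijection $\N^4\to\N$, it gives injections
$$
I(z)\times\N\subset\N\times V\times\N\ \longrightarrow\ A(z)\times\N^4\ \longrightarrow\ I'(z)\times\N . \qedhere
$$
\end{proof}

\subsection{Gaussian coordinates}

Let $\Pi$ be nonzero and dual integrable. With the notation of Theorem \ref{theo:basis}, the sets $I(z)=\{(n,v):v\in A_n(z)\}$ form an index field. We endow $\R$ with the standard Gaussian measure.

\begin{lem}\label{lem:coordinates}
The variables $\omega_{n,v}=W(\xi_{n,v}(z),x)$, for $(n,v)\in I(z)$, define an isomorphism over $Z$ from $Z\times X_\Pi$ onto $Z\ltimes\R^I$.
\end{lem}
\begin{proof}
The variables are jointly measurable in $(z,x)$. For a.e. $z$ the vectors $\xi_i(z)$, $i\in I(z)$, are orthonormal. Given $z$, the $\omega_i$ are therefore independent standard Gaussian variables, so the map preserves the measure. For fixed $g$, Fubini's theorem gives
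$$
W(\xi_{n,gv}(gz),gx)=W(\Pi(g)\xi_{n,v}(z),gx)=W(\xi_{n,v}(z),x)
$$
for a.e. $(z,x)$, so the map is equivariant. Since the basis is complete, for each $h\in D$
$$
x_h=\sum_{i\in I(z)}\langle h,\xi_i(z)\rangle\,\omega_i
$$
in $L^2(Z\times X_\Pi)$. Thus $z$ and the $\omega_i$ determine $x$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:relative}]
Identify $\R$ with $[0,1]$ by the Gaussian distribution function. Apply Lemma \ref{lem:coordinates}, and then Lemma \ref{lem:marks} with $I'(z)=V$.
\end{proof}

We will use this theorem with a Gaussian action in the role of $Z$. The next standard facts allow it.

\begin{lem}\label{lem:free}
Let $\Pi$ be nonzero and dual integrable. Then $\Ker\,\Pi$ is compact and $X_\Pi$ is ergodic. If $\Pi$ is also faithful, then $X_\Pi$ is essentially free. In particular $\Ber$ is ergodic and essentially free.
\end{lem}
\begin{proof}
Matrix coefficients of the regular representation vanish at infinity, so those of $\Pi$ do too. Hence the kernel is compact. Moreover, as $g\to\infty$,
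$$
\int e^{iW(\Pi(g)h,x)}e^{-iW(h',x)}d\mu(x)=e^{-\|\Pi(g)h-h'\|^2/2}\ \longrightarrow\ e^{-\|h\|^2/2}\,e^{-\|h'\|^2/2}.
$$
These exponentials span a dense subspace of the complex space $L^2(\mu)$, so the action is mixing. As $G$ is not compact, it is ergodic.

Almost surely the coordinates $x_h$, $h\in D$, are pairwise distinct. For such an $x$, the identity $gx=x$ forces $\Pi(g)h=h$ for all $h\in D$, that is, $g\in\Ker\,\Pi$. Finally, $\lambda$ is faithful, and it is dual integrable because $\ell_2(V)$ is the space of right $K$-invariant functions in $L^2(G)$.
\end{proof}

\begin{rem}
Suppose that $\Pi=\Pi_1\oplus\Pi_2$ is dual integrable, with $\Pi_1$ faithful and $\Pi_2\neq0$. Theorem \ref{theo:relative}, applied first with $Z=X_{\Pi_1}$ and then with $Z=\Ber$, already gives
$$
X_\Pi\cong X_{\Pi_1}\times X_{\Pi_2}\cong X_{\Pi_1}\times\Ber\cong\Ber\times\Ber\cong\Ber .
$$
The argument of the next section requires no such splitting. It also covers irreducible square integrable representations, which can occur when $G$ is not discrete.
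\end{rem}

\section{Absorption of an independent copy}\label{sec:absorption}

In this section $\Pi$ is faithful and dual integrable, $X=X_\Pi$ and $\Omega=X\times X$. We denote by $P:\Omega\to X$ the first projection. The space $X=\R^D$ has the product topology, for which it is Polish and the action is continuous. For a measure preserving map $\phi:\Omega\to X$ we write
$$
L^2(\phi)=\{f\circ\phi:f\in L^2(X)\}\subset L^2(\Omega).
$$
If measure preserving maps $\phi_j$ converge to $\phi$ in probability, then $\phi$ preserves the measure and
\begin{equation}\label{eq:continuity}
\|f\circ\phi_j-f\circ\phi\|_{L^2(\Omega)}\to0\quad\forall\,f\in L^2(X).
\end{equation}
This is clear for bounded continuous $f$, and extends by density because the composition operators are isometries.

\subsection{Coding by small perturbations}

\begin{prop}\label{prop:coding}
There are automorphisms $S_L$ of the $G$-system $\Omega$, for $L\geq2$, such that the maps $\phi_L=P\circ S_L$ converge to $P$ in probability and
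$$
\dist\big(f,L^2(\phi_L)\big)\to0\quad\forall\,f\in L^2(\Omega).
$$
\end{prop}
\begin{proof}
By Lemma \ref{lem:free} we may apply Sections \ref{sec:modules} and \ref{sec:relative} with the first copy of $X$ as the system $Z$. Renumber the fields of Theorem \ref{theo:basis} so that $A(x)=A_1(x)$ is nonempty for a.e. $x$. Write $\xi_v(x)=\xi_{1,v}(x)$ for $v\in A(x)$, and $\xi_v(x)=0$ otherwise. By Lemmas \ref{lem:marks} and \ref{lem:coordinates} there is an isomorphism over $X$
$$
\alpha:\Omega\to X\ltimes[0,1)^A,\qquad (x,x')\mapsto\big(x,\{u_v\}_{v\in A(x)}\big).
$$
It is fixed once and for all. The marks $u_v$ are the information that we want to record. For given $L$, we will choose in this order a grid size $\varepsilon$, an approximation $\zeta$ of $\xi$, and an angle $\theta$.

\medskip\noindent
\emph{The grid.} Let $t$ be a standard Gaussian variable. The law of $\lfloor t/\varepsilon\rfloor$ modulo $L$ tends to the uniform law on $\Z_L=\Z/L\Z$ as $\varepsilon\to0$. Take $\varepsilon$ small enough. After a modification on a set of probability at most $1/L$, we obtain a variable $b(t)$ that is exactly uniform on $\Z_L$ and satisfies
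\begin{equation}\label{eq:grid}
\mathbb{P}\big(b(t)\not\equiv\lfloor t/\varepsilon\rfloor \bmod L\big)\leq1/L .
\end{equation}
Each level set of $b$ is atomless, so $b$ is the first component of an isomorphism $t\mapsto(b(t),r(t))$ of $\R$ onto $\Z_L\times[0,1)$.

Apply this isomorphism to the coordinates $\omega_{1,v}$ of Lemma \ref{lem:coordinates}. The variables $r(\omega_{1,v})$ and $\omega_{n,v}$, $n\geq2$, are atomless independent marks, and they are conditionally independent of the $b(\omega_{1,v})$ given $x$. By Lemma \ref{lem:marks} they can be replaced by uniform marks indexed by $A(x)$. This gives a second isomorphism over $X$
$$
\beta:\Omega\to X\ltimes(\Z_L\times[0,1))^A,\qquad (x,x'')\mapsto\big(x,\{(b_v,r_v)\}_{v\in A(x)}\big),
$$
in which
\begin{equation}\label{eq:beta}
b_v=b\big(W(\xi_v(x),x'')\big).
\end{equation}

\medskip\noindent
\emph{The observable.} Choose $j$ with $2^{-j}\leq\varepsilon/L$, and set
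$$
\zeta_v(x)=\Pi(s_v(x))\,q_j\big(\Pi(s_v(x))^{-1}\xi_v(x)\big),\qquad y_v(x)=x_{\zeta_v(x)} .
$$
The field $\zeta$ is equivariant, takes values in the countable set $D$, and satisfies $\|\zeta_v(x)-\xi_v(x)\|\leq\varepsilon/L$. Moreover $y_{gv}(gx)=y_v(x)$.

For $(x,x'')\in\Omega$, the point $x\cos\theta+x''\sin\theta$ has law $\mu$, and it tends to $x$ as $\theta\to0$. Apply (\ref{eq:continuity}) to the indicators of the level sets of $\zeta_o$. We find $\theta\in(0,1/L)$ such that
\begin{equation}\label{eq:stable}
\mathbb{P}\big(\zeta_v(x\cos\theta+x''\sin\theta)\neq\zeta_v(x)\big)\leq1/L
\end{equation}
for $v=o$, and hence for every $v$ by equivariance.

\medskip\noindent
\emph{Encoding.} Define the integers $c_v(x)=\lfloor y_v(x)\cot\theta/\varepsilon\rfloor$. Given $(x,x')\in\Omega$ with $\alpha$-marks $u_v$, let $(x,x'')$ be the point whose $\beta$-marks are
\begin{equation}\label{eq:encode}
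b_v=\lfloor Lu_v\rfloor-c_v(x)\ \bmod L,\qquad r_v=Lu_v-\lfloor Lu_v\rfloor .
\end{equation}
For fixed $x$, these formulas apply to each mark a measure preserving bijection from $[0,1)$ onto $\Z_L\times[0,1)$, and $c_{gv}(gx)=c_v(x)$. Thus $(x,x')\mapsto(x,x'')$ is an automorphism of $\Omega$. In particular $(x,x'')$ has law $\mu\otimes\mu$. Rotations preserve $\mu\otimes\mu$ and commute with $G$, so
$$
S_L(x,x')=(x\cos\theta+x''\sin\theta,\ -x\sin\theta+x''\cos\theta)
$$
is an automorphism as well. Its first component is $\phi_L$. Since $\theta<1/L$ and the law of $(x,x'')$ does not depend on $L$, the maps $\phi_L$ converge to $P$ in probability.

\medskip\noindent
\emph{Decoding.} Consider the following function of $\phi_L$ alone:
$$
\widehat u_v=\frac{y_v(\phi_L)}{L\varepsilon\sin\theta}\in\R/\Z .
$$
Put $\omega_v=W(\xi_v(x),x'')$ and $e_v=x''_{\zeta_v(x)}-\omega_v$. Since $x''$ is independent of $x$, we have $\mathbb{E}\,e_v^2\leq(\varepsilon/L)^2$, and $\omega_v$ is standard Gaussian conditionally on $v\in A(x)$. We use (\ref{eq:stable}), Chebyshev's inequality, and (\ref{eq:grid}) together with (\ref{eq:beta}). They show that, outside an event of probability at most $3/L$, the condition $v\in A(x)$ implies
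$$
\zeta_v(\phi_L)=\zeta_v(x),\qquad |e_v|\leq\varepsilon,\qquad b_v\equiv\lfloor\omega_v/\varepsilon\rfloor\bmod L .
$$
When these three relations hold, $y_v(\phi_L)=y_v(x)\cos\theta+(\omega_v+e_v)\sin\theta$. Therefore
$$
\frac{y_v(\phi_L)}{\varepsilon\sin\theta}=\frac{y_v(x)\cot\theta}{\varepsilon}+\frac{\omega_v}{\varepsilon}+\frac{e_v}{\varepsilon}
$$
differs by at most $3$ from the integer $c_v(x)+\lfloor\omega_v/\varepsilon\rfloor$. By (\ref{eq:encode}), this integer is congruent to $\lfloor Lu_v\rfloor$ modulo $L$. We conclude that
\begin{equation}\label{eq:decode}
\mathbb{P}\big(v\in A(x),\ \dist_{\R/\Z}(\widehat u_v,u_v)>4/L\big)\leq3/L .
\end{equation}

\medskip\noindent
\emph{Conclusion.} Let $\mathcal{A}$ be the set of bounded complex functions $f$ on $\Omega$ such that $\mathbb{E}(f\,|\,\phi_L)\to f$ in $L^2$. Equivalently, $f$ is the $L^2$ limit of a uniformly bounded sequence of functions $f_L$, with $f_L$ measurable with respect to $\phi_L$. So $\mathcal{A}$ is a unital $*$-algebra, and it is closed under bounded $L^2$ limits. It is thus the algebra of bounded measurable functions of some $\sigma$-algebra.

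By (\ref{eq:continuity}), $\mathcal{A}$ contains all bounded functions of $x$. By (\ref{eq:continuity}) and (\ref{eq:decode}) it also contains, for each $v$,
$$
\mathbf{1}_{\{v\in A(x)\}}\,e^{2\pi iu_v}=\lim_{L\to\infty}\mathbf{1}_{\{v\in A(\phi_L)\}}\,e^{2\pi i\widehat u_v}.
$$
These functions generate the $\sigma$-algebra of $\Omega$, because $\alpha$ is an isomorphism. Hence $\mathcal{A}=L^\infty(\Omega)$, and the claim follows by density.
\end{proof}

\subsection{Passage to an exact isomorphism}

\begin{proof}[Proof of Theorem \ref{theo:absorption}]
The factor maps $\Omega\to X$, taken modulo null sets, form a complete metric space under convergence in probability. Indeed, a limit of factor maps preserves the measure, and it is equivariant because the action on $X$ is continuous. Let $\mathcal{O}$ be the closure in this space of
$$
\{P\circ S: S\ \textnormal{is an automorphism of}\ \Omega\}.
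$$
For $f\in L^2(\Omega)$ and $k\in\N$, the set
$$
\mathcal{U}(f,k)=\{\phi\in\mathcal{O}:\dist(f,L^2(\phi))<1/k\}
$$
is open in $\mathcal{O}$ by (\ref{eq:continuity}). It is also dense. To see this, fix an automorphism $S$ and let $\phi_L$ be given by Proposition \ref{prop:coding}. The maps $\phi_L\circ S$ belong to $\mathcal{O}$ and converge to $P\circ S$, while
$$
\dist\big(f,L^2(\phi_L\circ S)\big)=\dist\big(f\circ S^{-1},L^2(\phi_L)\big)\to0 .
$$
Let $\{f_n\}$ be dense in $L^2(\Omega)$. By Baire's theorem some $\phi$ belongs to all the sets $\mathcal{U}(f_n,k)$. The closed subspace $L^2(\phi)$ is then all of $L^2(\Omega)$. The spaces being standard, the factor map $\phi$ is invertible modulo null sets.
\end{proof}

\section{Characterization of Bernoulli Gaussian actions}\label{sec:characterization}

We can now assemble the proof of the main theorem and derive its corollaries.

\begin{proof}[Proof of Theorem \ref{theo:main}]
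Clearly $i.$ implies $ii.$ If $ii.$ holds, then no $g\neq e$ acts trivially on $X_\Pi$, because $g$ moves some coordinate of the Bernoulli shift. So $\Pi$ is faithful, and $iii.$ holds.

Assume $iii.$, and let $X_\Pi$ be a factor of $\Lambda^V$. Through $W$, the representation $\Pi$ embeds into the space of functions of mean zero in $L^2(\Lambda^V)$. Let $1,f_1,f_2,\dots$ be an orthonormal basis of $L^2(\Lambda)$. The products $\prod_{v\in E}f_{n(v)}(u_v)$, with $E\subset V$ finite and nonempty, form an orthonormal basis of that space. The group permutes this basis with compact open stabilizers. The space is therefore a countable sum of spaces $\ell_2(G/K')$ with $K'$ compact and open, and each of these embeds into $L^2(G)$. This proves $iv.$

Finally assume $iv.$ By Lemma \ref{lem:free}, both $X_\Pi$ and $\Ber$ are ergodic and essentially free. Use Theorem \ref{theo:absorption}, then Theorem \ref{theo:relative} with $Z=X_\Pi$, and then Theorem \ref{theo:relative} with $Z=\Ber$. This gives
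$$
X_\Pi\cong X_\Pi\times X_\Pi\cong X_\Pi\times\Ber\cong\Ber\times\Ber\cong\Ber . \qedhere
$$
\end{proof}

An invariant centered Gaussian process $\{x_v\}_{v\in V}$ defines a representation $\Pi$ on the closed linear span of its variables, with $\Pi(g)x_v=x_{gv}$. As a $G$-system, the process is isomorphic to $X_\Pi$. We use this identification in the next two proofs.

\begin{proof}[Proof of Corollary \ref{cor:process}]
Write $\psi=x_e$. If the process is isomorphic to an i.i.d. process, the latter is not deterministic, so $\Pi$ is dual integrable by Theorem \ref{theo:main}. By (\ref{eq:classical}) we can take $F=[\psi,\psi]$.

Conversely, given $F$, the vectors $F^{1/2}\rho(\gamma)^*\in L^2(\vn(\Gamma))$ satisfy
$$
\big\langle F^{1/2}\rho(\gamma)^*,F^{1/2}\rho(\gamma')^*\big\rangle_2=\tau_\Gamma(F\rho(\gamma^{-1}\gamma'))=\langle\Pi(\gamma)\psi,\Pi(\gamma')\psi\rangle .
$$
So $\Pi(\gamma)\psi\mapsto F^{1/2}\rho(\gamma)^*$ extends to an isometry that intertwines $\Pi(\gamma)$ with right multiplication by $\rho(\gamma)^*$. By the Plancherel theorem, $\Pi$ is dual integrable. Its kernel is a finite normal subgroup by Lemma \ref{lem:free}, hence trivial, and Theorem \ref{theo:main} applies.
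\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
The argument that $iii.$ implies $iv.$ in Theorem \ref{theo:main} shows, without using faithfulness, that $\Pi$ is dual integrable. By Lemma \ref{lem:free} its kernel is a compact normal subgroup, hence trivial. Theorem \ref{theo:main} gives $X_\Pi\cong\Ber$.

For a regular tree, a compact group of automorphisms fixes a vertex or the midpoint of an edge. If it is normal in the full automorphism group, it fixes all vertices or all midpoints, and so it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:splitting}]
The group $\Gamma_0$ is finite by Lemma \ref{lem:free}, so $\Gamma/\Gamma_0$ is infinite. A Helson map for $\Pi_r$ takes values in functions that are constant on the cosets of $\Gamma_0$. Thus $\Pi_r$ is a faithful and dual integrable representation of $\Gamma/\Gamma_0$. Theorem \ref{theo:main} for this group gives $X_{\Pi_r}\cong[0,1]^{\Gamma/\Gamma_0}$, and $X_\Pi\cong X_{\Pi_s}\times X_{\Pi_r}$.
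\end{proof}

\end{document}
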